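\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bqo}{\mathsf{BQO}}
\newcommand{\minor}{\leq_{\mathrm m}}
\newcommand{\fits}{\trianglelefteq}

\title[Countable partial orders under minors]{On the better quasi order of\\ countable partial orders under minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Laver proved Fra\"iss\'e's conjecture by showing that embeddability is a better quasi order ($\mathsf{BQO}$) on the countable linear orders. We extend this theorem to all countable partial orders. Embeddability, which has infinite antichains in this setting, is replaced by the minor relation, which allows us to contract sets that are connected by incomparabilities. On linear orders the two relations agree. As a consequence, Thomas's conjecture on minors of countable graphs holds for all incomparability graphs, even in its $\mathsf{BQO}$ form and without any bound on tree-width.
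\end{abstract}

\keywords{Better quasi order, Fra\"iss\'e's conjecture, partial order, graph minor, Thomas's conjecture}

\maketitle

\section{Introduction}

Two central results on well quasi orders are R.~Laver's~\cite{laver} solution of Fra\"iss\'e's conjecture and the graph minor theorem of N.~Robertson and P.~Seymour~\cite{robertson-seymour}. By the first, any infinite sequence of countable linear orders has a member that embeds into a later one. The second makes the same assertion for finite graphs and minors. Laver's proof establishes the stronger property of being a better quasi order~($\bqo$), which goes back to C.~Nash-Williams~\cite{nash-williams}.

Logicians have studied Laver's theorem in great detail. A.~Montalb\'an~\cite{montalban} reduced it to a $\bqo$-property of the antichain with three elements, A.~Freund~\cite{freund} showed that this property entails arithmetical transfinite recursion~($\mathsf{ATR}_0$), and A.~D.~Chopra~\cite{chopra} has recently shown that Fra\"iss\'e's conjecture is unprovable in~$\mathsf{ATR}_0$. Less is known about the mathematical reach of the theorem. For partial orders, embeddability has infinite antichains already in the finite case, such as the crowns. Positive results therefore concern restricted classes: S.~Thomass\'e~\cite{thomasse} treats the countable $N$-free orders, and G.~McKay~\cite{mckay} treats orders whose indecomposable subsets come from a class that is well behaved.

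For graphs, the main open problem is R.~Thomas's conjecture that the countable graphs are well quasi ordered by minors. Thomas refuted the version for uncountable graphs~\cite{thomas-counter} and proved that graphs of bounded tree-width are~$\bqo$~\cite{thomas-planar}. Unbounded tree-width is a serious obstacle. Indeed, A.~Georgakopoulos~\cite{georgakopoulos} has shown that the conjecture for rayless graphs is equivalent to the open statement that the finite graphs are~$\bqo$.

Here we prove that \emph{the class of all countable partial orders is $\bqo$ under minors} (Theorem~\ref{thm:main}). To say that $P$ is a minor of~$Q$ means that the elements $u\in P$ can be represented by disjoint sets $B_u\subseteq Q$, each connected in the incomparability graph of~$Q$, such that $B_u$ lies entirely below $B_v$ only if $u<v$. When $Q$ is linear, the sets~$B_u$ are singletons and we recover embeddability. Our theorem thus contains Laver's result on countable linear orders. It also implies Thomas's conjecture for all countable incomparability graphs (Corollary~\ref{cor:graphs}). This class includes the interval graphs and the permutation graphs, and it excludes no countable graph as a minor. We do not settle the conjecture for arbitrary countable graphs, and we do not determine the logical strength of our theorem. Throughout, we work in~$\mathsf{ZFC}$.

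The minor relation that we use is an instance of a known one. A partial order gives rise to a semicomplete digraph, which has an arc from $u$ to $v\neq u$ unless $v<u$. Under this translation, our relation becomes the minor relation of I.~Kim and P.~Seymour~\cite{kim-seymour}, with infinite branch sets allowed. Their theorem shows that the \emph{finite} partial orders are \emph{well} quasi ordered by minors. We also note that one cannot demand $B_u<B_v$ whenever $u<v$. This would lead to induced minors, for which G.~Ding~\cite{ding} has found an infinite antichain of interval graphs.

Let us outline the argument. An order can be cut into a lower and an upper part by removing a separator. As long as the separators have bounded size, the pieces can be reassembled with the help of Laver's theorem for labelled orders. We do this for one size after the other, as Kim and Seymour do in the finite case. The pieces must be linked by disjoint paths, an idea due to Thomas~\cite{thomas-planar}. To secure these links, we avoid cutting through certain regions with few neighbours (compare the well-linked regions in~\cite{albrechtsen}).

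The main difficulty is that no bound on the separators is available. For a sequence of finite orders, large separators are harmless, since they yield a minor that contains the first member of the sequence. This fails when the first member is infinite. We overcome the difficulty by showing that a piece with large separators fits into a piece with much larger separators so that many connected sets remain free. The free sets in the parts of a piece are used to represent the separators between these parts. The free sets of the whole piece are then assembled from its separators, so that no loss accumulates. Finally, we pass from bounded to unbounded separators by a diagonal argument, which is inspired by I.~K\v{r}\'{i}\v{z}'s~\cite{kriz-gap} work on the gap condition.

\section{Minors and bad arrays}

By an \emph{order} we mean a countable partial order. We view it as a graph in which two distinct vertices are adjacent when they are incomparable. All graph theoretic terms refer to this graph, and connected sets are non-empty. The theorems of Menger and Halin that we use can be found in~\cite{diestel}. We write $N(E)$ for the set of vertices outside of $E$ with a neighbour in~$E$, and we put $N[E]=E\cup N(E)$. Two sets \emph{touch} if they intersect or are joined by an edge. We write $C<D$ if $c<d$ holds for all $c\in C$ and $d\in D$.

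No vertex lies strictly between two adjacent ones. It follows that connected sets $C$ and~$D$ either touch or satisfy $C<D$ or $D<C$. In particular, the components of an order are linearly ordered. We say that $C$ \emph{covers} a set $U$ if it touches $\{u\}$ for every~$u\in U$.

\begin{definition}
A \emph{model} of an order $P$ in an order $Q$ consists of disjoint connected sets $B_u\subseteq Q$ for $u\in P$, called branch sets, such that $B_u<B_v$ entails $u<v$. If there is such a model, we call $P$ a \emph{minor} of~$Q$ and write $P\minor Q$. An order is \emph{tame} if the infinite antichain is not among its minors.
\end{definition}

The branch sets of adjacent vertices touch. Hence models can be composed, so that $\minor$ is a quasi order. Any order is a minor of the infinite antichain and thus of each order that is not tame.

We write $[Y]^\omega$ for the space of infinite subsets of an infinite $Y\subseteq\mathbb N$, and we put $X^-=X\setminus\{\min X\}$. An \emph{array} with \emph{base} $Y$ is a locally constant function $f$ on~$[Y]^\omega$. It is \emph{bad} for a relation $\sqsubseteq$ if $f(X)\sqsubseteq f(X^-)$ fails for all~$X$, and \emph{good} otherwise. A quasi order is $\bqo$ if it has no bad array. Any array with finite range becomes constant on a smaller base, by Ramsey's theorem for clopen sets (see~\cite{simpson}). We refer to this as \emph{thinning}. Whenever one array is derived from another, it is understood that the base may shrink.

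We need two classical results for relations that may not be transitive. Given a relation $\sqsubseteq$ on a set of labels, we compare labelled linear orders by asking for an embedding under which each label is $\sqsubseteq$-related to the label of the image.

\begin{theorem}[\cite{laver,kriz-witness}]\label{thm:laver}
For any bad array $f$ of labelled countable linear orders, there is a bad array $g$ such that each $g(X)$ occurs as a label in~$f(X)$.
\end{theorem}
\begin{proof}
When $\sqsubseteq$ is a quasi order, this is K\v{r}\'{i}\v{z}'s strengthening of Laver's theorem. In general, let $s(X)$ be the shortest initial segment of $X$ that determines $f(X)$ and has at least two elements. Replace each label $p$ in $f(X)$ by $(s(X),p)$. Consider the quasi order generated by $(s(X),p)\leq(s(X^-),q)$ for $p\sqsubseteq q$. Each generating step replaces the minimum of the first component by its second element. Hence $(s(X),p)\leq(s(X^-),q)$ can only hold by a single step, so that it is equivalent to~$p\sqsubseteq q$. The claim now follows from the case of quasi orders.
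\end{proof}

The second result is the minimal bad array lemma (see~\cite{nash-williams,simpson}). We include a proof in order to show that transitivity of $\sqsubseteq$ is not needed. For arrays, $g\prec f$ means that the base of $g$ is contained in the base of $f$ and that $g(X)\prec f(X)$ holds throughout. We read $g\preceq f$ in the same way.

\begin{lemma}\label{lem:minimal}
Let $\prec$ be a well founded strict partial order such that $p\sqsubseteq q'\prec q$ entails $p\sqsubseteq q$. For any bad array $f$ there is a bad $g\preceq f$ that admits no bad $h\prec g$.
\end{lemma}
\begin{proof}
For finite $a$, an $a$-array is a bad array whose base has $a$ as an initial segment. Call it $a$-minimal if no $a$-array lies $\prec$-below it. Call an $a$-array $f$ $a$-hopeless if there is no $a$-minimal $g\preceq f$.

We claim that any $a$-hopeless $f$ admits an $(a\cup\{y\})$-hopeless $g\preceq f$ for some $y$ above~$a$. If not, we recursively find $y_0<y_1<\ldots$ and $(a\cup\{y_n\})$-minimal arrays $g_n$ with $f\succeq g_0\succeq g_1\succeq\ldots$, where $y_n$ is removed from the base before $g_{n+1}$ is chosen. On the base $a\cup\{y_0,y_1,\ldots\}$, put $g(X)=g_n(X)$ for $y_n=\min(X\setminus a)$. This array is bad, since we have $g(X^-)\preceq g_n(X^-)$. As it is not $a$-minimal, there is an $a$-array $h\prec g$. If $y_n$ follows $a$ in the base of~$h$, we get $h\prec g_n$, against the choice of~$g_n$.

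If the lemma fails, then $f$ is $\emptyset$-hopeless. We may then alternate between the claim and the passage to a strictly smaller $a$-array. The union $X$ of the resulting sets $a$ lies in all bases, and the values at $X$ descend forever.
\end{proof}

Let us say that $H\subseteq P$ is \emph{shielded} in $P$ if some vertex of $P\setminus H$ is adjacent to all vertices of~$H$. A bad array $f$ of tame orders is \emph{critical} if every array $g$ with $g(X)$ shielded in $f(X)$ is good.

\begin{corollary}\label{cor:critical}
If $\minor$ is not $\bqo$, then there is a critical array.
\end{corollary}
\begin{proof}
For a bad array $f$, each order $f(X^-)$ is tame. So all values are tame once we remove the minimum of the base. Being shielded is a transitive relation. It is well founded on tame orders, since a descending sequence yields an infinite antichain. We conclude by Lemma~\ref{lem:minimal}.
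\end{proof}

\section{From cuts to disjoint tracks}

A set $U\subseteq P$ is \emph{$n$-inseparable} if $U\setminus Z$ lies in one component of $P\setminus Z$ whenever we have $|Z|<n$. Our structural results rest on the following consequence of tameness.

\begin{lemma}\label{lem:tame}
A tame order contains no infinite sets $U_1\supseteq U_2\supseteq\ldots$ such that each $U_n$ is $n$-inseparable.
\end{lemma}
\begin{proof}
Assume that there are such sets. We recursively choose disjoint sets $A_n$ of size~$n$ and systems $\mathcal L_n$ of $n$ disjoint paths from $A_n$ to $A_{n+1}$, such that $\mathcal L_n$ avoids the vertex set $F_n$ of $\mathcal L_1,\ldots,\mathcal L_{n-2}$. By Menger's theorem, it suffices to take $A_n\subseteq U_{m(n)}\setminus F_n$ for increasing indices $m(n)>n+|F_n|$.

The union $\Gamma$ of all these paths is locally finite. By following $\mathcal L_n,\mathcal L_{n+1},\ldots$ we get $n$ walks that start in~$A_n$, with each vertex on at most two of them. Menger's theorem and K\H{o}nig's lemma yield at least $n/2$ disjoint rays in~$\Gamma$. Due to Halin's theorem, $\Gamma$ contains infinitely many disjoint rays. After the deletion of any finite set, all of them have tails in the same component of our order.

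Infinitely many of the rays cannot touch pairwise, by tameness. So Ramsey's theorem provides rays $C_1<C_2<C_3$. Choose paths $D_i$ from $C_1$ to $C_3$ and vertices $c_i\in C_2$ for $i\in\mathbb N$, all disjoint from each other. Each $D_i$ covers~$C_2$. Hence the sets $D_i\cup\{c_i\}$ form a model of the infinite antichain.
\end{proof}

A \emph{cut} $\sigma$ of $P$ consists of a downward closed set $L_\sigma$ and an upward closed set $R_\sigma$ with $L_\sigma<R_\sigma$, such that the \emph{separator} $Z_\sigma=P\setminus(L_\sigma\cup R_\sigma)$ is finite. The \emph{size} of $\sigma$ is $|\sigma|=|Z_\sigma|$. Any sets $L<R$ with finite complement \emph{generate} a cut, by downward and upward closure. We write $\sigma\leq\tau$ if we have $L_\sigma\subseteq L_\tau$ and $R_\sigma\supseteq R_\tau$. This makes the cuts into a lattice. A non-empty chain of cuts of size at most $w$ has a supremum $(\bigcup L_\sigma,\bigcap R_\sigma)$. Its separator is contained in $Z_\sigma$ for all sufficiently large $\sigma$ in the chain, so that its size is at most~$w$. The same applies to infima.

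For $\sigma\leq\tau$, the \emph{piece} $[\sigma,\tau]$ is the order $P\setminus(L_\sigma\cup R_\tau)$. Its \emph{interior} is $R_\sigma\cap L_\tau$. The elements of $Z_\sigma\cap Z_\tau$ are its \emph{passing} vertices. A \emph{crossing} is a path in $[\sigma,\tau]$ that meets $Z_\sigma$ precisely in its first vertex and $Z_\tau$ precisely in its last.

\begin{lemma}\label{lem:cuts}
The following holds for all cuts $\sigma\leq\tau$:
\begin{enumerate}[label=(\alph*)]
\item Let $C$ and $D$ be connected. If $C$ is contained in neither $R_\sigma$ nor $L_\tau$ while $D$ meets both, then $C$ and $D$ touch. In particular, any such $C$ covers the interior of~$[\sigma,\tau]$.
\item If each cut $\rho$ with $\sigma\leq\rho\leq\tau$ has size at least~$w$, then $[\sigma,\tau]$ has $w$ disjoint crossings.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), note that $C<D$ entails $C\subseteq L_\tau$ while $D<C$ entails $C\subseteq R_\sigma$. Concerning~(b), let $Z$ be a finite set that meets all crossings. It contains the passing vertices. A component of $[\sigma,\tau]\setminus Z$ that meets $Z_\tau$ cannot meet~$Z_\sigma$. Hence it is contained in $R_\sigma$, so that it does not lie below a component that meets~$Z_\sigma$. Add to $L_\sigma$ all components that meet $Z_\sigma$ or lie below such a component, and add the others to~$R_\tau$. This generates a cut between $\sigma$ and $\tau$ with separator inside~$Z$. We get $|Z|\geq w$ and conclude by Menger's theorem.
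\end{proof}

A piece can be highly connected and still have few crossings, because the relevant paths run off to infinity. The next definition accommodates this case. We state conditions for the left end only. Their duals apply to the right end and to~$T$.

\begin{definition}
A \emph{corridor} is a tame order $A$ with a finite downward closed set~$S$ and a finite upward closed set~$T$, where each of the two ends is declared to be \emph{closed} or \emph{open}. The left end may only be open if $A\setminus S$ is non-empty, has no minimal element and has no lower bound in~$S$. A \emph{track} is a connected set $C\subseteq A$ that satisfies the following condition and its dual:
\begin{enumerate}[label=(\roman*)]
\item if the left end is closed, then $C$ meets~$S$,
\item if the left end is open, then there is no $a\in A\setminus S$ with $a<C$.
\end{enumerate}
The cuts of the corridor are those between $\bot=(\emptyset,A\setminus S)$ and $\top=(A\setminus T,\emptyset)$. They are called \emph{essential}, except for $\bot$ when the left end is open and for $\top$ when the right end is open.
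\end{definition}

The conclusion of (i) implies the one of~(ii). Thus each track covers the \emph{interior} $A\setminus(S\cup T)$. If we delete finitely many vertices from a corridor and keep the type of its ends, we get a corridor whose tracks are the old tracks that avoid these vertices.

\begin{lemma}\label{lem:essential}
The following holds in any corridor, together with its dual:
\begin{enumerate}[label=(\alph*)]
\item The essential cuts form a non-empty lattice, and each track meets each of their separators.
\item If the left end is open, any finite subset of $A\setminus S$ is contained in $R_\sigma$ for some essential cut~$\sigma$.
\item If $S$ and $T$ are disjoint, no track is contained in~$S$, and any two tracks touch.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that the left end is open. For a cut $\sigma\neq\bot$, some $a\in A\setminus S$ lies outside of~$R_\sigma$, since $A\setminus S$ has no lower bound in~$S$. As $a$ has infinitely many predecessors, $L_\sigma$ is infinite. Hence no track lies in~$R_\sigma$. The latter is clear for a closed end, and the claim about separators follows. For any cuts $\sigma$ and $\tau$, one of $L_\sigma\cap R_\tau$ and $L_\tau\cap R_\sigma$ is empty. So $L_\sigma\cap L_\tau$ is infinite if $L_\sigma$ and $L_\tau$ are, which yields the lattice property.

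It remains to prove (b) for a single $a\in A\setminus S$. Take an infinite descending chain below $a$ in the interior. By Lemma~\ref{lem:tame}, a finite set separates two of its members $c<c'$. The resulting components yield a cut with $c$ on the left and $c'$ on the right. Remove $T$ from its left side and $S$ from its right side. This gives an essential cut with $a$ on the right. If the left end is closed, then $\bot$ is essential, so that the lattice in (a) is never empty.

The first claim in (c) is clear if the right end is closed. Otherwise we have $S\subseteq L_\sigma$ for an essential cut~$\sigma$, and (a) applies. As each track has a vertex in $A\setminus S$, no track lies above another.
\end{proof}

We now derive a version of Menger's theorem for tracks.

\begin{lemma}\label{lem:packing}
A subset $F$ of a corridor $A$ contains at least $s$ disjoint tracks under either of the following assumptions:
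\begin{enumerate}[label=(\alph*)]
\item We have $F=A$ and all essential cuts have size at least~$s$.
\item The set $F\setminus Z$ contains a track whenever we have $|Z|<s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a cut of the order $F$ relevant if it lies between the restrictions of two essential cuts. In both cases, relevant cuts have size at least~$s$. Starting from any relevant $\lambda_{-1}$, we define relevant cuts $\lambda_{-1}\geq\lambda_0\geq\lambda_1\geq\ldots$ as follows. If the left end is closed, each $\lambda_n$ with $n\geq0$ is the restriction of~$\bot$. Otherwise, pick essential cuts $\sigma_n$ with $\bigcup_n R_{\sigma_n}=A\setminus S$. Let $\lambda_n$ have minimal size among the relevant cuts below both $\lambda_{n-1}$ and the restriction of~$\sigma_n$. By minimality and Lemma~\ref{lem:cuts}, there are disjoint crossings of $[\lambda_{n+1},\lambda_n]$ that end in all vertices of~$Z_{\lambda_n}$.

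Define $\lambda_{-1}\leq\mu_0\leq\mu_1\leq\ldots$ dually. Take at least $s$ disjoint crossings of $[\lambda_0,\mu_0]$ and extend them in both directions. The resulting sets are disjoint and connected. They meet $S$ if the left end is closed, and they are contained in no $R_{\sigma_n}$ if it is open. The right end is dual.
\end{proof}

All corridors that have an open end will come from the following observation.

\begin{lemma}\label{lem:wide}
Let $[\sigma,\tau]$ be a piece of a tame order, with non-empty interior and $|\sigma|,|\tau|\leq K$. Assume that all cuts strictly between $\sigma$ and $\tau$ have size at least~$K$. Put $S=Z_\sigma$ and $T=Z_\tau$. Declare the left end to be closed precisely if $[\sigma,\tau]\setminus S$ has a minimal element, and dually. Then $[\sigma,\tau]$ is a corridor with $K-1$ disjoint tracks.
\end{lemma}
\begin{proof}
A lower bound of $[\sigma,\tau]\setminus S$ in $S$ could be moved into~$L_\sigma$. This would generate a cut of size below $K$ strictly between $\sigma$ and~$\tau$. So we have a corridor, and its cuts correspond to those between $\sigma$ and~$\tau$. If the left end is closed, we can move a minimal element from $R_\sigma$ into the separator, which shows $|\sigma|+1\geq K$. Now apply Lemma~\ref{lem:packing}(a).
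\end{proof}

\section{Channels of growing width}

In this section, we show that corridors with more and more tracks cannot form a bad array inside a critical one. The relation that we use allows us to omit some vertices from the model, but it requires that many tracks remain free. We fix the constant $e=125\,000$.

\begin{definition}
A \emph{channel} $q$ consists of a corridor $(A,S,T)$ and an integer $k=k(q)\geq1$, called its \emph{width}, such that there are $k$ disjoint tracks and we have $S\cap T=\emptyset$ and $|S|,|T|\leq2k$. We write $q^\circ$ for the interior. For channels $p$ and~$q$, we write $p\fits q$ if there is a set $E$ with $|E|\leq e\cdot k(p)$ and a model of $p^\circ\setminus E$ in $q^\circ$ that is disjoint from at least $k(q)/1000$ disjoint tracks of~$q$.
\end{definition}

For each channel $q=(A,S,T)$ of width $k\geq1000$, we fix a decomposition as described in the following three steps.

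\begin{construction}[Windows and blocks]
Take a maximal chain $\mathcal C$ among the cuts of $q$ that have size at most~$10k$. It contains $\bot$ and $\top$ and is closed under suprema and infima. Assume first that there is an essential $\sigma_0\in\mathcal C$.

Given an essential $\sigma_i\neq\top$, let $\sigma_{i+1}$ be the least cut above $\sigma_i$ in $\mathcal C$ whose separator contains fewer than $k/2$ vertices of~$Z_{\sigma_i}$. It has an immediate predecessor $\alpha_i\geq\sigma_i$ in~$\mathcal C$, as $Z_{\sigma_i}$ is finite and has at least $k$ elements. If there is no such cut, put $\sigma_{i+1}=\top$. Define $\sigma_{-1},\sigma_{-2},\ldots$ dually. The pieces $W_i=[\sigma_i,\sigma_{i+1}]$ are the \emph{windows} of~$q$. Each window that is neither first nor last has fewer than $k/2$ passing vertices. If there is no first window, the infimum of the $\sigma_i$ will thus have size below~$k$ and cannot be essential. In this case, the left end is open and we have $\bigcup_iR_{\sigma_i}=A\setminus S$. Hence each vertex of $q^\circ$ lies in some window.

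A window with at least $k/4$ passing vertices is \emph{plain} and forms a single \emph{block}. Any other window $W_i$ is \emph{split} into the blocks $[\sigma_i,\alpha_i]$ and $[\alpha_i,\sigma_{i+1}]$, with a dual choice of $\alpha_i$ for $i<0$. A block of a split window is \emph{wide} if it has non-empty interior and fewer than $k/2$ passing vertices. If $\mathcal C$ contains no essential cut, we let $[\bot,\top]$ be the only window, which forms a single wide block. In all cases, wide blocks lie between consecutive members of~$\mathcal C$. Any other block with non-empty interior has at least $k/4$ passing vertices.

A vertex belongs \emph{properly} to a window if it lies in it without being passing. Each vertex belongs properly to at most two windows. A window is \emph{special} if it is first or last or if more than $k/100$ vertices of $S\cup T$ belong properly to it. Otherwise it is \emph{ordinary}. There are at most $802$ special windows.
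\end{construction}

\begin{construction}[Traces and joints]
Assume that $W_i$ is not the last window, and put $\sigma=\sigma_i$ and $\tau=\sigma_{i+2}$. If $W_i$ is the only window, we proceed in the same way with $\sigma=\bot$ and $\tau=\top$. When $\sigma=\bot$ is not essential, we use Lemma~\ref{lem:essential} to replace it by an essential cut whose separator consists of vertices from $S$ and from the interior of the first block. We treat $\tau$ dually, keeping $\sigma\leq\tau$.

Take $k$ disjoint crossings of $[\sigma,\tau]$. If $W_i$ is not first, discard those that start with a passing vertex of~$W_i$. The remaining ones then start in $L_{\sigma_{i+1}}$ and end in $R_{\sigma_i}$, and each of their vertices belongs properly to $W_i$ or to $W_{i+1}$. If both of these windows are ordinary, discard the at most $k/50$ crossings that meet $S\cup T$ as well. Keep $\lceil k/100\rceil$ crossings.

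Follow each of them from its start. Whenever it enters the interior of a block, jump from the vertex of entry to its last vertex in this interior. The set of visited vertices is a \emph{trace} with \emph{index}~$i$. It becomes connected if we add, for each block that it enters, a connected set that covers the interior of this block.

A \emph{joint} is a vertex that lies in a trace or in one of the two separators of a block. There are at most $k/20$ joints in the interior of a block and at most $31k$ in a window. The \emph{core} of a block is its interior without the joints. So each vertex of $q^\circ$ is a joint or lies in a unique core.
\end{construction}

\begin{construction}[Children]
By Lemma~\ref{lem:wide}, a wide block is a corridor with $10k-1$ disjoint tracks. Delete its passing vertices, its vertices from $S\cup T$ and the joints in its interior. We view the result as a channel of width~$5k$, which we call a \emph{wide child} of~$q$.

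An ordinary plain window has $k$ disjoint crossings. Pick $\lceil k/4\rceil$ of them that avoid the passing vertices, the set $S\cup T$ and the joints in the interior. The core together with their first and last vertices is a channel of width $\lceil k/4\rceil$ with closed ends. We call it a \emph{narrow child} of~$q$.

In both cases, the interior of the child is the core of its block, and each track of the child covers the whole interior of this block. The remaining blocks are \emph{bare}. The core of a block that is not wide is shielded in~$A$.
\end{construction}

The next lemma explains how free tracks are assembled.

\begin{lemma}\label{lem:assemble}
Let $q$ have width $k\geq1000$. Assume that a set $F$ contains
\begin{enumerate}[label=(\roman*)]
\item at least $k/1000$ traces with index $i$, for each index $i$ of traces,
\item at least $k/1000$ disjoint tracks of each wide child,
\item at least $k/1000$ passing vertices of each block that has non-empty interior and is not wide.
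\end{enumerate}
Then $F$ contains at least $k/1000$ disjoint tracks of~$q$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:packing}(b). Given $|Z|<k/1000$, pick one object that avoids~$Z$ from each family in (i) to~(iii). Let $C_i$ consist of the chosen trace with index~$i$ and the chosen objects for the blocks that it enters. This set is connected. By Lemma~\ref{lem:cuts}(a) for $\sigma_i\leq\sigma_{i+1}$, the sets $C_{i-1}$ and $C_i$ touch. Hence $C=\bigcup_iC_i$ is connected.

We verify the condition for the left end. If this end is closed, the first trace starts in~$S$. If there is no first window, it suffices to note that $C$ is contained in no~$R_{\sigma_i}$. In the remaining case, the first trace starts in $S$ or in the interior of the first block. The object for this block is a passing vertex, which lies in~$S$, or a track of a wide child with open left end. Such a track lies above no element of $A\setminus S$.
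\end{proof}

If we apply the lemma to the complement of a model, we get the following.

\begin{corollary}\label{cor:monotone}
For $k(q)\geq1000$, each of the following entails $p\fits q$:
\begin{enumerate}[label=(\alph*)]
\item We have $p\fits q'$ for a wide child $q'$ of~$q$.
\item We have $p^\circ\minor(q')^\circ$ for a narrow child $q'$ of~$q$.
\end{enumerate}
\end{corollary}

To represent the joints of one channel, we must spend some of the free material in another. Assume that we are given at least $k(q')/1000$ disjoint tracks in each child $q'$ of~$q$. By a \emph{supply} with index $i$ we mean any of the following families:
\begin{enumerate}[label=(\arabic*)]
\item the traces with index~$i$, if $W_i$ and $W_{i+1}$ are ordinary,
\item the given tracks of a child in~$W_i$,
\item for a bare block with non-empty interior in an ordinary window~$W_i$, the passing vertices of this block that belong properly to $W_i$ and are not in $S\cup T$, viewed as singletons.
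\end{enumerate}
In (3), the window is split, so that there are at least $k/2-k/4-k/100$ members. Thus each supply consists of at least $k/4000$ disjoint subsets of~$q^\circ$. All their vertices belong properly to $W_i$ or $W_{i+1}$. It follows that each vertex occurs in at most twelve supplies. Members of different supplies can only meet in joints.

A single joint may lie in many windows. The point of the next lemma is that we can keep our choices from piling up in any one window.

\begin{lemma}\label{lem:select}
There is a constant $c\geq1$ with the following property. For $n\geq1$ and $k\geq cn$, one can select $n$ members of each supply, so that all selected sets are disjoint and their union contains at most $cn$ joints of any window.
\end{lemma}
\begin{proof}
Consider a supply with index $i$ and $m$ members. As $W_i\cup W_{i+1}$ contains at most $62k$ joints, fewer than $m/4$ members contain more than $c_1=10^6$ joints. Discard these. Order all $m$ members by the supremum of the indices of the windows that they meet, and discard the last $\lceil m/4\rceil$. Do the same for the infimum and the first $\lceil m/4\rceil$. At least $m/4-2$ members remain.

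Assume that a remaining member meets a window $W_j$ with $j>i+1$. Then at least $m/4\geq k/16000$ members meet a window with index at least~$j$, so that they meet~$Z_{\sigma_j}$. This can only happen for a bounded number of supplies, since each of the at most $10k$ vertices of $Z_{\sigma_j}$ occurs in at most twelve of them. By symmetry, there is a constant $c_2$ such that each window meets remaining members of at most $c_2$ supplies.

Now treat the countably many supplies one after the other, selecting among the remaining members. The earlier selections contain at most $2c_1c_2n$ joints of $W_i\cup W_{i+1}$. So they rule out at most that many members of a supply with index~$i$. If $c\geq c_1c_2$ is large enough, then $n$ members are still available.
\end{proof}

We say that an array $g$ of channels \emph{diverges} if $k(g(X))$ tends to infinity with $\min X$. In this case, we may assume that all widths are at least~$1000$. For any constant $d>1$, thinning also achieves $k(g(X^-))\geq d\cdot k(g(X))$. Indeed, we can make the parity of $\lfloor\log_dk(g(X))\rfloor$ constant and ensure that this number increases from $X$ to~$X^-$.

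\begin{proposition}\label{prop:children}
Let $g$ be a diverging array of channels that is bad for~$\fits$. Then there is an array $h$ for which one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item Each $h(X)$ is a wide child of $g(X)$, and $h$ is bad for~$\fits$.
\item Each $h(X)$ is a narrow child of $g(X)$, and $h$ is bad for~$\fits$.
\item Each $h(X)$ is the core of a bare block of $g(X)$, and $h$ is bad for~$\minor$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a window \emph{marked} if its index differs by at most two from that of a special window. There are at most $4010$ marked windows. By thinning, we assume that their number is constant and that we have $k(g(X^-))\geq1000c\,(186+5e)\cdot k(g(X))$.

Label each window by its position among the marked ones (or by~$0$), by the list of the kinds of its blocks (wide, with a narrow child, or bare), and by the corresponding children or cores. Two labels are related if position and kinds agree while the children and cores are related by $\fits$ and~$\minor$. A bad array of labels yields one of (a) to (c), by thinning. Assume that there is none. Then Theorem~\ref{thm:laver} provides channels $p=g(X)$ and $q=g(X^-)$ with an increasing map $\varphi$ between their windows that respects the labels. We derive the contradiction~$p\fits q$.

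For each block of~$p$, we have a model in the core of the corresponding block of~$q$. It represents all vertices of the core, except for at most $5e\cdot k(p)$ \emph{omitted} vertices in the case of a child. Each child $q'$ of $q$ has at least $k(q')/1000$ disjoint tracks that avoid these models. Form the supplies of $q$ with these tracks, and apply Lemma~\ref{lem:select} with $n=(186+5e)\cdot k(p)$. As the branch set of an omitted vertex, we take a selected track of the corresponding child of~$q$.

Let $E$ consist of the joints of $p$ that lie in a marked window. We have $|E|\leq4010\cdot31\cdot k(p)\leq e\cdot k(p)$. Consider a joint $v\in p^\circ\setminus E$. Let $J_v$ be the smallest interval of indices that includes the images of all windows containing~$v$. As $\varphi$ is a bijection between the marked windows, no marked window has its index in~$J_v$. Hence all windows within distance two of $J_v$ exist and are ordinary.

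To form $B_v$, take one selected trace for each index within distance one of~$J_v$. For each block that these traces enter, add a selected member of its supply of type (2) or~(3). The set $B_v$ is connected, as in the proof of Lemma~\ref{lem:assemble}. For $j\in J_v$, the traces with indices $j-1$, $j$ and $j+1$ meet $L_{\sigma_j}$, $W_j$ and $R_{\sigma_{j+1}}$, respectively. Thus
\begin{equation}\label{eq:cover}
B_v\text{ meets and covers }W_j\text{ for each }j\in J_v.\tag{$\star$}
\end{equation}
If $v$ draws on a supply with index~$i$, it lies in a window whose image is within distance two of~$i$, or in the last window whose image precedes~$W_i$. So at most $6\cdot31\cdot k(p)$ joints draw on any supply. By the choice of~$n$, no selected set needs to be used twice.

We now have disjoint connected sets $B_u\subseteq q^\circ$ for all $u\in p^\circ\setminus E$. To see that they form a model, consider distinct $u$ and~$v$. If they lie in the same core and neither is omitted, we invoke the given model. If they lie in the same core and one is omitted, their branch sets touch, since tracks cover the interior and touch each other. If they lie in a common window and one is a joint, their branch sets touch by~\eqref{eq:cover}. In the remaining case, we may assume that all blocks containing $u$ precede those containing~$v$, which yields $u<v$. Let $[\alpha,\beta]$ be the image of a block that contains~$u$. Then $B_u$ meets $L_\beta$, by Lemma~\ref{lem:essential}(c) in the case of an omitted vertex. On the other hand, $B_v$ meets a later block and is not contained in~$L_\beta$. So $B_v<B_u$ fails, as required.

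Finally, remove all branch sets from~$q$, and write $k=k(q)\geq1000cn$. We retain at least $k/100-2cn$ traces for each index, at least $k/200-n-cn$ disjoint tracks of each wide child, and at least $k/4-cn$ passing vertices of every other block with non-empty interior. Lemma~\ref{lem:assemble} yields the free tracks that are needed for $p\fits q$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:channels}
Let $f$ be a critical array, and let $g$ be a diverging array of channels such that each $g(X)$ is a suborder of~$f(X)$. Then $g$ is good for~$\fits$.
\end{theorem}
\begin{proof}
Let $\prec$ be the transitive closure of being a wide child. This relation is well founded. Indeed, the widths along a descending sequence would tend to infinity. The interiors would then be infinite and nested, and the interior of a channel of width~$k$ is $k$-inseparable, because it is covered by $k$ disjoint tracks. This contradicts Lemma~\ref{lem:tame}.

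Assume that $g$ is bad. By Corollary~\ref{cor:monotone}(a) and Lemma~\ref{lem:minimal}, there is a minimal bad array $g_0\preceq g$, which still diverges. Apply Proposition~\ref{prop:children} to~$g_0$. Case~(a) is excluded by minimality, and case~(c) is excluded since $f$ is critical. We thus get a bad array of narrow children, which diverges as well. By repeating the argument, we find bad arrays $g_n$ with bases $Y_0\supseteq Y_1\supseteq\ldots$ such that $g_{n+1}(X)^\circ$ is contained in the interior of a narrow child of~$g_n(X)$.

Pick $y_1<y_2<\ldots$ with $y_n\in Y_n$. On the base formed by these numbers, put $h(X)=g_n(X)^\circ$ for $\min X=y_n$. Each $h(X)$ is shielded in~$f(X)$. So there is an $X$ with $h(X)\minor h(X^-)$. For $\min X=y_n$, the set $h(X^-)$ lies in the interior of a narrow child of $g_n(X^-)$. By Corollary~\ref{cor:monotone}(b) we get $g_n(X)\fits g_n(X^-)$, even though $g_n$ is bad.
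\end{proof}

\section{From bounded separators to better quasi orders}

It remains to extract a diverging array of channels from a critical array. For this purpose, we cut along separators of bounded size and keep track of their vertices.

\begin{definition}
A \emph{named order} is a tame order $P$ with a map $\nu$ from a finite set of names into~$P$. The values of $\nu$ are its \emph{roots}. We write $(P,\nu)\minor(Q,\mu)$ if the sets of names agree, $\nu(a)=\nu(b)$ is equivalent to $\mu(a)=\mu(b)$, and there is a model of $P$ in $Q$ with $\mu(a)\in B_{\nu(a)}$ for every name~$a$.
\end{definition}

In any array of named orders, the names will come from one finite set. We may thus assume that the number of roots is constant.

In the end, we will need to connect the roots to a highly inseparable set. The following lemma locates the obstructions. In a named order with $r$ roots, a \emph{zone} is an $r$-inseparable set that has more than $2r$ elements and contains no root.

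\begin{lemma}\label{lem:pockets}
Any named order with $r$ roots has a family of connected sets, called pockets, with the following properties:
\begin{enumerate}[label=(\alph*)]
\item Distinct pockets do not touch. Each pocket $E$ avoids the roots and satisfies $|N(E)|<r$.
\item For each pocket $E$ and each cut $\rho$, the size of $E\cap Z_\rho$ is at least the minimum of $|N(E)\cap L_\rho|$ and $|N(E)\cap R_\rho|$.
\item If a zone meets no pocket, it is joined to the roots by $r$ disjoint paths.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $d(E)=|N(E)|$. By counting the contribution of each vertex, one gets the familiar inequalities
\begin{align*}
d(E\cap E')+d(E\cup E')&\leq d(E)+d(E'),\\
d(E\setminus N[E'])+d(E'\setminus N[E])&\leq d(E)+d(E').
\end{align*}
Say that $E$ encloses a zone $U$ if it meets~$U$, avoids the roots and has $d(E)<r$. We then have $U\subseteq N[E]$. So any two sets that enclose $U$ share a vertex of~$U$.

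For a zone $U$ that is enclosed by some set, consider the enclosing sets with minimal value $d=m$. By the first inequality, they are closed under finite intersections. Let $E_U$ be the intersection of all of them. Any vertex of $N(E_U)\cup(U\setminus E_U)$ lies in $N(E)$ for all sufficiently small sets $E$ of this kind. So there are at most $m$ such vertices. Hence $E_U$ is the least enclosing set with value~$m$. It is connected, as one of its components encloses~$U$.

Two sets $E=E_U$ and $E'=E_{U'}$ are nested or do not touch. To see this, assume first that $E$ meets~$U'$. Then $E\cap E'$ meets $U'$, and we have $d(E\cup E')\geq d(E)$. The first inequality yields $d(E\cap E')\leq d(E')$ and hence $E'\subseteq E$. The case where $E'$ meets $U$ is symmetric. Otherwise, $E\setminus N[E']$ meets $U$ while $E'\setminus N[E]$ meets~$U'$. The second inequality then forces $E\setminus N[E']=E$.

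The sets $E_{U'}$ that contain a given $E_U$ will thus form a chain. We take the unions of these chains as pockets. If $E$ is such a union, we have $N(E)\subseteq N(E_U)$ for a sufficiently large member $E_U$ of the chain. This yields~(a). Assume that (b) fails for~$E$ and~$\rho$. Then $E\cap Z_\rho$ has fewer than $r$ elements, so that $U$ meets $E_U\setminus Z_\rho$, say within~$L_\rho$. But
\begin{equation*}
N(E_U\cap L_\rho)\subseteq(N(E_U)\setminus R_\rho)\cup(E\cap Z_\rho)
\end{equation*}
has fewer than $d(E_U)$ elements, against minimality. If the paths in (c) do not exist, Menger's theorem yields a set that encloses the zone, which must then meet a pocket.
\end{proof}

We fix pockets for each named order. A cut is \emph{admissible} if its separator meets no pocket.

\begin{lemma}\label{lem:admissible}
Assume $\sigma\leq\rho\leq\tau$ with admissible $\sigma$ and~$\tau$. Then there is an admissible cut of size at most $|\rho|$ between $\sigma$ and~$\tau$.
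\end{lemma}
\begin{proof}
Let $E$ be a pocket that meets~$Z_\rho$. It lies in the interior of $[\sigma,\tau]$. By Lemma~\ref{lem:pockets}(b) and symmetry, we may assume $|N(E)\cap R_\rho|\leq|E\cap Z_\rho|$. No element of $R_\rho$ lies below~$E$, so that we have $L_\rho\cup E<R_\rho\setminus N[E]$. These sets generate a cut between $\sigma$ and~$\tau$. Its separator lies in $(Z_\rho\setminus E)\cup(N(E)\cap R_\rho)$. So it has size at most $|\rho|$ and meets fewer pockets than~$Z_\rho$. We conclude by induction.
\end{proof}

A \emph{$w$-piece} of a named order $P$ is a piece $[\sigma,\tau]$ between admissible cuts of size at most~$w$, such that all admissible cuts strictly between them have size at least~$w$. We view it as a named order, whose roots are the vertices of $Z_\sigma\cup Z_\tau$ and the roots of $P$ that it contains. In particular, $P$ is a $0$-piece of itself.

\begin{proposition}\label{prop:pieces}
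Let $P$ be an array of named orders. If there is a bad array that assigns a $w$-piece of $P(X)$ to each~$X$, the same holds with $w+1$ in place of~$w$.
\end{proposition}
\begin{proof}
For each of the given pieces $[\sigma,\tau]$, fix a maximal chain $\mathcal C$ of admissible cuts of size $w$ strictly between $\sigma$ and~$\tau$. If $\mathcal C$ is empty, we already have a $(w+1)$-piece. By thinning, we may assume that it is never empty. Its infimum $\alpha$ equals $\sigma$ or lies in~$\mathcal C$, and dually for its supremum~$\beta$.

The \emph{bags} are $[\sigma,\alpha]$, $[\beta,\tau]$ and the pieces between consecutive members of~$\mathcal C$. They are $(w+1)$-pieces. For $v\in R_\alpha\setminus R_\beta$, consider the supremum of the cuts in $\mathcal C$ that have $v$ on the right and the infimum of the others. These yield a unique bag $[\gamma,\delta]$ with $v\in R_\gamma\setminus R_\delta$. There is a dual statement for the left sides. It follows that the bags form a countable linear order and that each vertex of $[\sigma,\tau]$ lies in a non-empty interval of bags.

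For $\gamma<\delta$ in~$\mathcal C$, Lemmas~\ref{lem:cuts} and~\ref{lem:admissible} yield $w$ disjoint crossings of $[\gamma,\delta]$. These finite paths contain the separators of all cuts in $\mathcal C$ between $\gamma$ and~$\delta$. In this range, the separator will thus change across finitely many bags, and it is constant otherwise. Fix $w$ disjoint crossings for each bag between consecutive members of~$\mathcal C$. They combine into $w$ disjoint and possibly infinite paths, the \emph{strands}, each of which has one vertex in every separator from~$\mathcal C$. The vertices of $Z_\alpha$ and $Z_\beta$ lie on strands as well.

In each bag $b$ we keep the old names. In addition, we name the vertices $\ell_i(b)$ and $r_i(b)$ in which the $i$-th strand meets its left and right separator. Here the first bag only receives the names $r_i$ that apply, and the last bag only the names~$\ell_i$. For bags $b<b'$, each common vertex has the form $r_i(b)=\ell_i(b')$. Furthermore, if both sides of this equation are defined, it holds precisely if we have $\ell_i(d)=r_i(d)$ for all bags $d$ with $b<d<b'$.

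Label each bag by itself, with tags for the first and last one. If the proposition fails, Theorem~\ref{thm:laver} yields an $X$ and an increasing map $\varphi$ from the bags at $X$ to the bags at $X^-$ that respects the tags and satisfies $b\minor\varphi(b)$. We combine the witnessing models, which we call local. Let $B_v$ be the union of the local branch sets of $v$ and of the subpaths of strands from $r_i(\varphi(b))$ to $\ell_i(\varphi(b'))$, for all $b<b'$ with $v=r_i(b)=\ell_i(b')$. This set is connected.

Since coincidences between names are preserved, $r_i(\varphi(b))=\ell_i(\varphi(b'))$ entails $r_i(b)=\ell_i(b')$. Hence local branch sets of distinct vertices are disjoint. Now consider one of the subpaths that were added for~$v$. It meets a bag $\varphi(d)$ only in one of its ends or, for $b<d<b'$, in the vertex $\ell_i(\varphi(d))=r_i(\varphi(d))$. These vertices lie in local branch sets of~$v$. If two added subpaths intersect, one contains an end of the other, so that they were added for the same vertex. This shows that the sets $B_v$ are disjoint.

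For vertices in a common bag, the condition on models holds locally. Assume that all bags containing $u$ precede those containing~$v$. Then there is a bag $b=[\gamma,\delta]$ that contains $u$ and has $u\in L_\delta$. We get $v\in R_\delta$ and thus $u<v$. The local branch set of $u$ in $\varphi(b)=[\gamma',\delta']$ avoids $Z_{\delta'}$ and hence lies in $L_{\delta'}$. As $B_v$ meets a later bag, $B_v<B_u$ fails. We have found a model that respects the old names, against the assumption that the given array is bad.
\end{proof}

By iterating the proposition, we obtain a dichotomy.

\begin{corollary}\label{cor:dichotomy}
Let $P$ be a bad array of named orders with $r$ roots, and let $K\geq r$. There is a bad array $Q$ of named suborders $Q(X)\subseteq P(X)$, in which the roots of $P(X)$ remain roots if they occur, such that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item Each $Q(X)$ has fewer than $r$ roots.
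\item Each $Q(X)$ is a $K$-piece of $P(X)$ that meets no pocket.
\end{enumerate}
\end{corollary}
\begin{proof}
Proposition~\ref{prop:pieces} yields a bad array of $K$-pieces $[\sigma,\tau]$. After thinning, we have (b) or each piece contains a pocket $E$ in its interior. In the second case, consider the cut whose left side consists of the vertices below all of~$E$ and whose right side is the upward closure of~$E$. It lies between $\sigma$ and~$\tau$, and its separator is contained in~$N(E)$. So it is admissible of size below~$K$ and must coincide with~$\sigma$. The dual argument applies to~$\tau$, which gives $[\sigma,\tau]=N[E]$. All roots of this piece lie in~$N(E)$, so that (a) holds.
\end{proof}

We now combine the results on bounded and unbounded separators.

\begin{theorem}\label{thm:main}
The countable partial orders are $\bqo$ under the minor relation.
\end{theorem}
\begin{proof}
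If not, Corollary~\ref{cor:critical} yields a critical array~$f$. Starting with $b_0=1$, put
\begin{equation*}
K_n=2000\,b_n,\qquad t_n=2(K_0+\ldots+K_n),\qquad b_{n+1}=(n+3)\,t_n+b_n+eK_n.
\end{equation*}
We construct bad arrays $P_n$ and $Q_n$ of named orders, with bases $Y_0\supseteq Y_1\supseteq\ldots$ and
\begin{equation*}
f(X)=P_0(X)\supseteq Q_0(X)\supseteq P_1(X)\supseteq Q_1(X)\supseteq\ldots,
\end{equation*}
such that $Q_n(X)$ is a $K_n$-piece of $P_n(X)$ that meets no pocket. Both $Q_n(X)$ and $P_{n+1}(X)$ will have at most $t_n$ roots. As $P_0$ has no roots, Corollary~\ref{cor:dichotomy} yields~$Q_0$. Given $Q_n$, we apply the corollary repeatedly with $K=K_{n+1}$. After finitely many occurrences of case~(a), we reach an array $P_{n+1}$ for which case~(b) provides~$Q_{n+1}$.

Let $U_n(X)$ consist of the vertices of $Q_n(X)$ that are not roots. These sets decrease with~$n$. We may assume $|U_n(X)|\geq K_n$, since a bad array cannot have finitely many values up to isomorphism. All cuts between the ends of $Q_n(X)$ are admissible. By Lemma~\ref{lem:wide}, this piece is a corridor with $K_n-1$ disjoint tracks.

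For $j\leq n$, it follows that $U_n(X)$ is a zone of $P_j(X)$ that meets no pocket. By Lemma~\ref{lem:pockets}(c), there are disjoint paths in $P_j(X)$ that lead from all its roots to $U_n(X)$ and meet this set only in their last vertices. Choose $M_n(X)\subseteq U_n(X)$ of size $b_n$ so that it contains these last vertices for all $j\leq n$. We let the choices depend on the given orders only, so that they are locally constant.

Pick $y_0<y_1<\ldots$ with $y_n\in Y_{n+1}$. On the base formed by these numbers, put
\begin{equation*}
h(X)=U_n(X)\setminus M_n(X)\qquad\text{for }\min X=y_n.
\end{equation*}
We claim that there is an $X$, with first elements $y_n<y_m$, such that
\begin{enumerate}[label=(\roman*)]
\item after the removal of at most $eK_n$ vertices, $h(X)$ has a model in $h(X^-)$,
\item there are $b_m$ disjoint connected subsets of $Q_m(X^-)$ that avoid this model and cover $U_m(X^-)$.
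\end{enumerate}
By thinning, there are two cases. In the first, $Q_n(X)$ has at least $K_n/4$ passing vertices whenever $\min X=y_n$. Then $h(X)$ is shielded in $f(X)$, so that $h$ is good. This gives~(i), and passing vertices witness~(ii). In the second case, there are always fewer than $K_n/4$ passing vertices. Delete them from the corridor $Q_n(X)$, along with the at most $2b_n$ interior vertices outside of~$h(X)$. What remains is a channel of width $K_n/2$ with interior~$h(X)$. The claim follows from Theorem~\ref{thm:channels}, as we have $K_m/2000=b_m$.

We now derive $P_{n+1}(X)\minor P_{n+1}(X^-)$, which is a contradiction. Add one vertex of $M=M_m(X^-)$ to each of the sets from~(ii), which avoid $M$ by construction. This yields disjoint connected sets $D_x\ni x$ for $x\in M$. They touch each other and all branch sets from~(i).

In view of $n+1\leq m$, the roots of $P_{n+1}(X^-)$ are joined to $M$ by disjoint paths that avoid the model. Fix a spanning tree in each $D_x$, and choose such paths with as few edges outside of these trees as possible. By a standard rerouting argument, $D_x$ can only meet the paths if one of them ends in~$x$. Otherwise we could follow the tree from $x$ until it first meets a path, and divert this path to~$x$, which would save an edge. So at least $b_m-t_n$ of the sets $D_x$ avoid the paths.

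For each vertex of $P_{n+1}(X)$ that is not a root and has a branch set in~(i), we keep this branch set. There are at most $2t_n+b_n+eK_n\leq b_m-t_n$ other vertices. Assign to each of them its own set $D_x$ that avoids the paths. In the case of a root, add the path that starts in the root with the same name. The result is connected, as $D_x$ covers~$M$. Each new branch set touches all other branch sets. We have thus obtained a model that respects the names.
\end{proof}

To finish, we record the consequence for Thomas's conjecture. An incomparability graph is the graph of some partial order. Graph minors are understood in the usual sense, with connected branch sets that may be infinite.

\begin{corollary}\label{cor:graphs}
The countable incomparability graphs are $\bqo$ under graph minors. In particular, any infinite sequence of such graphs has a member that is a minor of a later one.
\end{corollary}
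\begin{proof}
Choose an order for each graph. In a model of one order in another, the branch sets of adjacent vertices are joined by an edge. So the model witnesses the minor relation between the graphs, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
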